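\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newenvironment{proof}{\noindent{\bf Proof}:\quad}{\hfill$\square$\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\ct}{\mathsf t}
\newcommand{\cs}{\mathsf s}
\newcommand{\gain}{\mathfrak g}
\newcommand{\supp}{\operatorname{supp}}
\begin{document}

\title{Mean field fermions on the collisional time scale:\\
derivation of the quantum Lenard-Balescu equation in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The nonlinear quantum Lenard-Balescu equation is derived from the Hamiltonian dynamics of an infinitely extended Fermi gas with $N$ internal states and coupling constant $1/N$. For homogeneous, linearly stable, quasi-free initial data we prove that Slater closure persists up to the time $\tau_0N$, where $\tau_0>0$ does not depend on $N$. On this time scale the momentum distribution converges to the solution of the kinetic equation, with Pauli blocking and the full dynamical screening. The potential need not be small. It is subject to fixed ultraviolet and infrared cutoffs, and the space dimension is fixed but large.
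\end{abstract}

\smallskip\noindent
{\bf Mathematical subject codes:} 82C10, 82C40, 81V70, 35Q40, 81T18

\section{Introduction}

This article asks how long the Hartree-Fock description of mean field fermions remains valid, and what replaces it afterwards. Bardos, Golse, Gottlieb and Mauser \cite{BGGM}, answering a question of Spohn \cite{Sp}, considered the Hamiltonian
\begin{equation}\label{H0}
H=\sum_jL_j+\frac1N\sum_{i<j}V_{ij}
\end{equation}
with a bounded two-body operator $V$. They showed that the correlations of a state keep the form they have in a Slater determinant, a property they called {\it Slater closure}, and they deduced the time-dependent Hartree-Fock (TDHF) equation. Their result concerns times that stay bounded as $N\to\infty$. In later work, such as \cite{BPS} for the semiclassical scaling and \cite{FPS} for extended gases, the estimates either hold for short times or deteriorate at least exponentially in time.

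Kinetic theory makes a prediction for much longer times. A spatially homogeneous state is a stationary solution of the TDHF equation. The correlations that this equation neglects are of order $1/N$, and their effect should accumulate and change the momentum distribution in a time of order $N$. The change should be irreversible and be governed by the equation of Lenard and Balescu \cite{Len,Bal}, whose quantum form is found in \cite{Bal2,Gue}. In this equation two particles collide through a potential screened by all the others. The cross section therefore depends on the unknown distribution and contains all orders in $V$.

The rigorous results we know of for Hamiltonian dynamics stop well before this time scale. For classical particles, Duerinckx and Saint-Raymond \cite{DSR} and Duerinckx \cite{Due} identified the Lenard-Balescu operator as the first correction to the mean field, for times up to a small power of $N$. Le Bihan \cite{LB} obtained a quantum analogue, with Boltzmann statistics, for times shorter than $\log N$. On these intervals the distribution moves by $o(1)$. The collisional time scale is reached in \cite{DLB} for a toy model. The weak coupling limit of a Fermi gas is a related problem in which screening is absent; see \cite{ESY,BCEP,LS,CC,MNST}.

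Theorem~\ref{main} derives the nonlinear Lenard-Balescu equation on its own time scale. To our knowledge no such derivation from Hamiltonian dynamics, classical or quantum, was available. We use the Hamiltonian (\ref{H0}) in infinite volume, with $\hbar=1$ and with a number of particles per unit volume of order $N$. The particles have $N$ internal states, so that this density is compatible with the exclusion principle at bounded momenta. There is no noise, and no hypothesis is made on the state at positive times.

The proof rests on a balance between two exponentials. The Heisenberg equation for the field is Lipschitz, so errors grow at most like $e^{Ct}$. We construct an approximate solution whose error is $e^{-cN}$. It therefore stays accurate up to a small multiple of $N$, which is the collisional time scale. To obtain such a small error we must control perturbation theory up to an order proportional to $N$, and we can afford to lose only a constant factor at each order. Most of the work goes into this bound.

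Several ingredients are borrowed. Time contours, dressed propagators and the screened interaction are standard in many-body theory \cite{KB,Kel,Hed,SvL}, and contours with several loops appear in \cite{AFI}. The plan of expanding the field to high order and sorting the resulting graphs comes from wave kinetic theory \cite{LS,DH}. We reach couplings that are not small by a conformal change of variable, as in \cite{Bar}. Lemma~\ref{forests} was suggested by the graph bounds of \cite{MS} and by the trellis decomposition of linear codes.

The theorem falls short of the physical conjecture in several respects. As in Lanford's theorem \cite{Lan}, the kinetic time is short. The data are homogeneous. The interaction is cut off at large momenta and at small momentum transfers. Finally, the dimension must exceed an absolute constant $d_0$, which is large and which we do not compute. We extract the dispersive decay $|t|^{-d/2}$ from only a small fraction of the lines of a graph, and this is not enough when $d=3$.

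Section~2 describes the states. Section~3 introduces the Hamiltonian and the kinetic equation, and ends with the statement of the theorem. Section~4 sets up the perturbation series. Its graphs are estimated in Section~5 and summed in Section~6. Section~7 constructs the dressed propagators and finds their kinetic limit, and Section~8 compares the series with the true dynamics. An appendix treats the existence of the dynamics and gives examples of stable data.

\section{Homogeneous Fermi gases and Slater closure}

The one-particle space is $L^2(\R^d)\otimes\mathbb C^N$. Its CAR algebra is generated by fields with
\[
\{a_\alpha(k),a^*_\beta(k')\}=\delta_{\alpha\beta}\,\delta(k-k'),\qquad 1\le\alpha,\beta\le N .
\]
We write $\hat K(q)=\int e^{-iq\cdot x}K(x)\,dx$, $\bar dk=(2\pi)^{-d}dk$, $\jb x=1+|x|$ and $\jb{u,x}=1+|u|+|x|$. Fix real functions $\phi,\chi\in C_c^\infty(\R^d)$ with $0\le\chi\le1$ and $\chi=1$ on $\supp\phi$. The smeared fields
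\[
\eta_\alpha(x)=(2\pi)^{-d/2}\int\chi(k)e^{ik\cdot x}a_\alpha(k)\,dk,\qquad
\psi_\alpha=\phi(-i\nabla)\eta_\alpha
\]
are bounded operators. The symbol $\eta^\#$ stands for $\eta$ or $\eta^*$.

A state that is invariant under translations and under $U(N)$ has a {\it momentum distribution} $f$, with $0\le f\le1$. It is defined by the requirement that $a^*_\alpha(k)a_\beta(k')$ have expectation $\delta_{\alpha\beta}\delta(k-k')f(k)$. Trace norms are not available in infinite volume, so we use a local form of the closure condition of \cite{BGGM}.

\begin{definition}
The $n$-th {\bf closure defect} of a state $\varrho$ is
\begin{align*}
\mathcal D_n(\varrho)=\sup\Big|\,&\varrho\big(\eta^*_{\alpha_1}(x_1)\cdots\eta^*_{\alpha_n}(x_n)\,
\eta_{\beta_n}(y_n)\cdots\eta_{\beta_1}(y_1)\big)\\
&-\det\big[\varrho(\eta^*_{\alpha_i}(x_i)\eta_{\beta_j}(y_j))\big]_{i,j}\Big|,
\end{align*}
the supremum being over all positions and indices. A sequence of states has {\bf Slater closure} if each $\mathcal D_n$ tends to $0$ along it.
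\end{definition}

From now on $\varrho$ denotes the gauge invariant quasi-free state with a given smooth momentum distribution $f_0:\R^d\to(0,1)$. Its closure defects vanish. We work in its GNS representation, whose cyclic vector $\Omega$ is separating.

For real $\gamma$, let $\Theta_\gamma$ be the multiplicative map on polynomials in the smeared fields given by
\[
\Theta_\gamma a(k)=(1/f_0(k)-1)^{\gamma}a(k),\qquad
\Theta_\gamma a^*(k)=(1/f_0(k)-1)^{-\gamma}a^*(k).
\]
This is the modular group of $\varrho$ at an imaginary time. If $J$ is the modular conjugation, Tomita's theorem \cite{BR} says that $JBJ$ commutes with the CAR algebra for every $B$ in that algebra, and that for a polynomial $A$
\begin{equation}\label{tomita}
A\Omega=JBJ\Omega,\qquad B=\Theta_{1/2}(A^*),\qquad B^*=\Theta_{-1/2}(A).
\end{equation}

\section{The Lenard-Balescu equation}

Let $V$ be real and even, with $\hat V\in C_c^\infty(\R^d\setminus\{0\})$, and put $\omega_k=|k|^2/2$. The Hamiltonian is
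\begin{equation}\label{Ham}
\begin{split}
H={}&\sum_\alpha\int\omega_k\,a^*_\alpha(k)a_\alpha(k)\,dk\\
&+\frac1{2N}\sum_{\alpha,\beta}\iint V(x-y)\,\psi^*_\alpha(x)\psi^*_\beta(y)\psi_\beta(y)\psi_\alpha(x)\,dx\,dy .
\end{split}
\end{equation}
It generates a group of automorphisms of the CAR algebra (see the appendix), under which the fields obey
\begin{equation}\label{Heis}
i\partial_t\eta_\alpha=-\tfrac12\Delta\eta_\alpha+F_\alpha(\eta),\qquad
F_\alpha(\eta)=\phi(-i\nabla)\Big[\frac1N\sum_\beta\big(V*\psi^*_\beta\psi_\beta\big)\psi_\alpha\Big].
\end{equation}
Let $\varrho_t$ be the state at time $t$ and $f_N(t)$ its momentum distribution. Outside $\supp\phi$ we have $f_N(t)=f_0$.

Write $f_k=f(k)$ and $\phi_k=\phi(k)$. For $\operatorname{Im}\lambda\ge0$, the {\it dielectric function} of a distribution $f$ is
\[
\epsilon_f(q,\lambda)=1-\hat V(q)\int\phi_p^2\phi_{p+q}^2\,
\frac{f_p-f_{p+q}}{\lambda+\omega_p-\omega_{p+q}+i0}\,\bar dp .
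\]
The quantum Lenard-Balescu equation is
\begin{equation}\label{LB}
\partial_\tau f=Q(f),\qquad f(0)=f_0,
\end{equation}
where, with $k'=k-q$ and $p'=p+q$,
\begin{align*}
Q(f)(k)=2\pi\iint&\frac{\big(\hat V(q)\phi_k\phi_p\phi_{k'}\phi_{p'}\big)^2}{|\epsilon_f(q,\omega_k-\omega_{k'})|^2}\;
\delta(\omega_k+\omega_p-\omega_{k'}-\omega_{p'})\\
&\times\big[f_{k'}f_{p'}(1-f_k)(1-f_p)-f_kf_p(1-f_{k'})(1-f_{p'})\big]\,\bar dp\,\bar dq .
\end{align*}

\begin{definition}
The distribution $f_0$ is {\bf stable} if $\epsilon_{f_0}(q,\lambda)\notin(-\infty,0]$ for all $q$ and all $\lambda$ with $\operatorname{Im}\lambda\ge0$.
\end{definition}

This is the Penrose condition for all the potentials $zV$ with $0\le z\le1$. The appendix shows that it allows potentials of any strength.

\begin{theorem}\label{main}
There is an absolute constant $d_0$ with the following property. Let $d\ge d_0$ and $\sigma=\lceil0.9d\rceil$, and let $f_0$ be stable. Then there is $\tau_0>0$ such that (\ref{LB}) has a unique solution with $f-f_0\in C^1([0,\tau_0];H^\sigma(\R^d))$, and for all large $N$ and all $0\le t\le\tau_0N$,
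\[
\|f_N(t)-f(t/N)\|_{L^1}\le\frac{C}{\sqrt N},\qquad
\mathcal D_n(\varrho_t)\le\frac{C_n}{N}\quad(n\ge2).
\]
The constants $\tau_0$, $C$ and $C_n$ do not depend on $N$ or $t$.
\end{theorem}

The TDHF solution with these data is constant. The theorem shows that it is a correct approximation for all $t=o(N)$. If $Q(f_0)\ne0$, it fails at $t=\tau N$ for every small $\tau>0$.

Below, $C$ and $c$ are positive constants that may depend on $d,\phi,\chi,V,f_0$, but not on $N$, on the time, or on the graph under consideration. We always take $d$ and $N$ large.

\section{The perturbation series and its graphs}

Since $\epsilon_{f_0}\to1$ as $\lambda\to\infty$, stability gives a closed complex neighborhood $\mathcal U$ of $[0,1]$, symmetric about the real axis, on which $1+z(\epsilon_{f_0}-1)$ is bounded away from zero. For $\kappa<1$ close to $1$, the function
\[
Z(\xi)=\frac{\log(1-\kappa\xi)}{\log(1-\kappa)}
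\]
maps the disc $|\xi|\le R:=\kappa^{-1/2}$ into $\mathcal U$. Its Taylor coefficients are real, $Z(0)=0$ and $Z(1)=1$. Replace $F$ by $Z(\xi)F$ in (\ref{Heis}), and let
\[
\eta^\xi=\sum_{n\ge0}\xi^n\eta^{(n)}
\]
be the formal power series solution. Each $\eta^{(n)}_\alpha(t,x)$ is a polynomial in the initial fields. For $0\le t\le T$ we shall estimate the coefficients of
\begin{equation}\label{corr}
\varrho\Big(\prod_{i=1}^I\Theta_{\gamma_i}\big((\eta^\#)^{\xi_i}_{\alpha_i}(t,x_i)\big)\Big),
\qquad\gamma_i\in\{0,\pm\tfrac12\},
\end{equation}
where the $\xi_i$ are independent variables. We recall the usual diagrammatic form of such a series \cite{SvL}. All identities in this section are identities of formal power series.

\medskip\noindent{\it The contour.}
The $i$-th factor is represented by an external point on a {\it loop}, which runs from $0$ to $T$ and back along two {\it branches}. The loops are joined in the order of the factors, from right to left. A point $\ct$ of the resulting contour has a real time $t$, and carries the coupling $z(\ct)=Z(\xi_i)$ of its loop. Composition of kernels by the oriented contour integral is denoted by $\circ$. By Wick's theorem the free propagator is $e^{-i(t-s)\omega_k}g_0(\ct,\cs;k)$. For $\ct$ on loop $i$ and $\cs$ on loop $j$,
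\[
g_0(\ct,\cs)=(1/f_0-1)^{\gamma_i-\gamma_j}\times
\begin{cases}1-f_0&\text{if $\ct$ comes after $\cs$},\\-f_0&\text{otherwise}.\end{cases}
\]

\noindent{\it Dressed lines.}
Write the full propagator as $e^{-i(t-s)\omega_k}g(\ct,\cs;k)$, and let $G(\ct,\cs;x)$ be the inverse Fourier transform of its product with $\phi^2$. The bubble $P$ and the screened interaction $W$ are given by
\begin{equation}\label{W}
\begin{gathered}
P(\ct,\cs;x)=-G(\ct,\cs;x)\,G(\cs,\ct;-x),\\
\hat W=\hat W_0+\hat W_0\circ\hat P\circ\hat W,\qquad
\hat W_0=-iz(\ct)\hat V\,\delta(\ct,\cs).
\end{gathered}
\end{equation}
Dyson's equation is
\begin{equation}\label{Dyson}
g=g_0+g_0\circ S\circ g,\qquad S=S_1+S',\qquad
S_1=\frac1N\,e^{i(t-s)\omega_k}\phi_k^2\,\widehat{WG}(k),
\end{equation}
where $S'$ is described below. The part of $S_1$ that comes from $W_0$ is the exchange term of the TDHF equation. The direct term vanishes because $\hat V(0)=0$.

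In a diagram, each internal point meets one incoming line $G$, one outgoing line $G$, and one line $W/N$. We call the lines $G$ {\it edges}. They join up into open and closed {\it strands}, and each closed strand carries a factor $-N$. A line $W/N$ together with its two end points is a {\it vertex}, so that every vertex has degree four. The value of a diagram is the product of its lines, integrated over the internal points. Distinct diagrams occur with coefficient $\pm1$. At an external point of (\ref{corr}) the form factor $\phi$ is replaced by $\chi$.

Since the lines are dressed, the diagrams contain no bubbles and no self-energy insertions. A bubble is a closed strand through two points. A self-energy insertion is a set of vertices joined to the rest by only two edges. All edge cuts have even size, so we are led to the following class.

\begin{definition}
An {\bf admissible graph} $\Gamma$ is a $4$-edge-connected graph with a root $o$ of degree $2\nu\ge4$ and $m\ge1$ further vertices as above, such that $\Gamma-o$ is connected, no edge joins $o$ to itself, and every closed strand avoiding $o$ passes through at least three points. Its {\bf order} $w$ is $m$ minus the number of these closed strands. The edges at $o$ are not labelled.
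\end{definition}

The diagrams of (\ref{corr}) factor into connected components. A component is either one full propagator between two external points, or it becomes an admissible graph when its $2\nu$ external points are merged into a root. In the second case it carries the factor $N^{-w}$.

The term $S'$ is $e^{i(t-s)\omega_k}\phi_k^2$ times the sum of the irreducible self-energy diagrams with at least two vertices. Such a diagram becomes admissible, with $\nu=2$, if we close its open strand by an extra edge $e_0$ and take either end vertex of $e_0$ as the root. The root contributes $1/N$ and lies on at most one closed strand, so the factor is at most $N^{-w}$.

\medskip\noindent{\it Strand graphs and blocks.}
The {\it strand graph} of $\Gamma$ has the strands of $\Gamma-o$ as nodes, joined by the $m$ interaction lines. It is connected, and its closed strands have degree at least three. Hence
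\begin{equation}\label{order}
\nu-1\le w\le m\le3w,
\end{equation}
and the strand graph has $w-\nu+1$ independent cycles.

A {\it block} is a set $U$ of non-root vertices that is joined to the rest of $\Gamma$ by exactly four edges. A block is connected and has two open strands. Its order $w(U)$ is the number of its vertices minus the number of its closed strands. If $w(U)=1$, its strand graph is a tree whose only possible leaves are the open strands and whose other nodes have degree at least three. Therefore
\begin{equation}\label{single}
w(U)=1\quad\text{if and only if $U$ is a single vertex.}
\end{equation}
In particular a diagram of $S'$ with $w=1$ has two vertices. It has no bubble, so its factor is $N^{-2}$.

\medskip\noindent{\it Causality.}
A kernel is {\it causal} if it depends only on the two real times, on the two loops, and on which point comes first on the contour. On a single loop we denote its two values by $K^>$ (when $\ct$ comes after $\cs$) and $K^<$.

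Assign the points of a diagram with causal lines to loops, and keep only the lines that have both ends on the same loop. Suppose that one of the resulting components contains no external point. No line depends on the branch of the point of this component with the largest real time, where points joined by $W_0$ count as one. The two branches have opposite orientations, so their contributions cancel. Thus we may impose the following rule:
\begin{equation}\label{rule}
\text{\it each point is connected, within its loop, to an external point.}
\end{equation}
The same cancellation removes the points that are later than all the external points of their loop. It follows that diagrams with causal lines are causal, and that $g(\ct,\cs)$ and $W(\ct,\cs)$ can be computed on the one or two loops that contain $\ct$ and $\cs$.

\section{Oscillatory integrals on a graph}

Let $\Gamma$ be admissible, with edge set $E$, and give each point a time in $[0,T]$. Let $u_e$ be the time of the head of the edge $e$ minus that of its tail. Let $u_v$ be the difference between the two times of the vertex $v$.

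A {\it flow} is a family $(k_e)$ in $\R^d$ that conserves momentum at each vertex. It determines the momentum $q_v$ through each interaction line, as the difference of two of the $k_e$. We integrate over flows with Lebesgue measure for the momenta off a spanning tree; this measure does not depend on the tree. Take $\zeta\in C_c^\infty(\R^d\setminus\{0\})$ with $0\le\zeta\le1$ and $\zeta=1$ on $\supp\hat V$. Every diagram will be a superposition, over $y_e,x_v\in\R^d$, of the integrals
\begin{equation}\label{A}
A=\int\prod_eh_e(k_e)\prod_v\zeta(q_v)e^{ix_v\cdot q_v},\qquad
h_e(k)=\chi(k)e^{-iu_e\omega_k+iy_e\cdot k}.
\end{equation}
In the self-energy case the root is included in the second product, the factor $h_{e_0}$ is omitted, and $k_{e_0}=k$ is held fixed. Then $A=A(k)$, and the bounds on $|A|$ below are uniform in $k$. Clearly $|A|\le C^m$.

By stationary phase, the inverse Fourier transform of $h_e$ satisfies
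\begin{equation}\label{disp}
|\check h_e(x-y_e)|\le C\jb{u_e}^{-d/2}\big\langle x/\jb{u_e}\big\rangle^{-d-1}.
\end{equation}
Put $\ell_e=\log\jb{u_e}$, except that $\ell_{e_0}$ is defined as the largest of the other $\ell_e$. For $B\subset E$ put $\ell(B)=\sum_{e\in B}\ell_e$.

\begin{definition}
The {\bf gain} $\gain$ is the maximum of $\ell(B)-\ell(X\cap Y)$ over all triples $X,Y\subset E$, $B\subset E\setminus(X\cup Y)$ such that the two ends of each edge of $B$ are connected by a path in $X$ and also by a path in $Y$.
\end{definition}

We may assume that $X$ and $Y$ are forests. An edge can be removed from $X$ at the price of at most one edge of $B$: if the ends of some edge of $B$ become disconnected, we move that edge into $X$, and this restores the components of $X$. The same is true of $Y$. Two consequences follow. First, deleting an edge of $\Gamma$ lowers $\gain$ by at most $2\max\ell$. Second,
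\begin{equation}\label{trunc}
\text{replacing every $\ell_e$ by $\min(\ell_e,\mu)$ does not increase $\gain$.}
\end{equation}
Indeed, take an optimal triple for the truncated weights and remove from $X$ the edges of $X\cap Y$ with $\ell_e>\mu$. Its truncated value does not decrease, and afterwards its true value is at least as large.

\begin{lemma}\label{forests}
We have $|A|\le C^me^{-d\gain/6}$. In the self-energy case, for any two distinct edges $e_1,e_2\ne e_0$,
\[
\|A\|_{L^2(\supp\chi)}\le C^m\jb{u_{e_1}}^{-d/2}\jb{u_{e_2}}^{-d/2}.
\]
\end{lemma}

\begin{proof}
Expand each $\zeta$ in plane waves. The vertex factors then only change the $y_e$, so we may drop them. Let $X,Y,B$ be a triple as above, with $X$ and $Y$ forests, and suppose first that $X\cap Y=\emptyset$.

For $e\in B$ let $c_e$ and $c'_e$ be the unit flows, equal to $1$ on $e$, around the cycles in $X\cup\{e\}$ and $Y\cup\{e\}$. Let $\mathcal F$ be the space of flows that vanish on $B$. Every flow is uniquely $p+\sum_{e\in B}k_ec'_e$ with $p\in\mathcal F$, and the measure is $dp\prod_Bdk_e$. Set
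\[
\Psi(p)=\prod_{e\notin Y\cup B}h_e(p_e),\qquad
\Psi'(p)=\prod_{e\in Y}h_e(p_e)\prod_{e\notin X\cup Y\cup B}{\bf 1}(p_e\in\supp h_e).
\]
The flow $c'_e-c_e$ lies in $\mathcal F$, and $\Psi'$ does not depend on the momenta in $X$. Hence
\[
A=\int_{\mathcal F}dp\,\Psi(p)\int\Psi'\Big(p+\sum_{e\in B}k_e(c'_e-c_e)\Big)\prod_{e\in B}h_e(k_e)\,dk_e .
\]
Each integral over $k_e$ is a Fourier multiplier on $L^2(\mathcal F)$, of norm at most $C\|\check h_e\|_\infty\le Ce^{-d\ell_e/2}$. Using a spanning tree of $\Gamma-B$ that contains $Y$, we see that $\|\Psi\|_2\le C^m$. A tree that contains $X$ gives $\|\Psi'\|_2\le C^m$. So $|A|\le C^me^{-d\ell(B)/2}$.

In general, expand $h_e$ in plane waves for each $e\in X\cap Y$. By (\ref{disp}) this costs $\|\check h_e\|_1\le Ce^{d\ell_e/2}$. The momenta on the forest $X\cap Y$ are linear functions of the others, so the plane waves are absorbed in the remaining $y_e$. We may then contract $X\cap Y$ and apply the first case. This gives $|A|\le C^me^{-d\gain/2}$.

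In the self-energy case, fixing $k$ only translates the functions $h_e$. The argument therefore applies to $\Gamma-e_0$, whose gain $\gain'$ is at least $\gain-2\max\ell$. Also $\gain'\ge\max\ell$, because the ends of any edge are joined by two further edge-disjoint paths in $\Gamma-e_0$. Hence $\gain'\ge\gain/3$.

For the last claim we use the theorem of Tutte and Nash-Williams \cite{Die}: a graph has two edge-disjoint spanning trees if every partition of its vertices into $j$ parts is crossed by at least $2(j-1)$ edges. This holds for $\Gamma-e_1-e_2$. The two trees $X,Y$ use all of its $2m$ edges. Integrate $A(k)$ against a function $h_{e_0}\in L^2$ and take $B=\{e_1,e_2\}$ above. Now $\|\Psi\|_2\|\Psi'\|_2=\prod_{e\notin B}\|h_e\|_2$, and the claim follows by duality.
\end{proof}

The gain can be small, because the edges along a ladder yield no decay. We now show that ladders and blocks are the only obstructions.

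Suppose that some edges are declared {\it short} and the others {\it long}. A {\it cluster} is a connected component of the graph of short edges. Its {\it degree} is the number of ends of long edges in it. A cluster is {\it regular} if it has degree four and does not contain $o$. Such a cluster is a block, and all edges inside it are short.

A {\it bead} is a regular cluster that is joined by two edges to each of two other clusters. A {\it chain} is a maximal path of beads. A {\it link} is the pair of edges between two consecutive beads. Let $h$ be the total degree of the clusters that are not beads. There are at most $h/4$ chains.

The two open strands of a bead $U$ either pass from one neighbor to the other, or both turn back. We define the {\it cost} $c(U)$ to be $w(U)$ in the first case and $w(U)-1$ in the second. A chain is {\it direct} if in one of its beads a strand turns back after passing through a single point. Every link of a direct chain consists of two edges $e,e'$ in opposite directions, and $k_e-k_{e'}=\pm q_v$ for the vertex $v$ containing that point.

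By (\ref{single}), beads of cost $0$ occur only in direct chains. Two of them cannot be consecutive, since they would enclose a bubble.

A bead of cost $1$ in a chain that is not direct is called {\it critical}. If its strands pass through, it is a single vertex. If they turn back, its strand graph has one cycle and no leaves, so it consists of two interaction lines between the two open strands. We call this a {\it rung}. A rung has two vertices joined by two edges, and each of them is adjacent to both neighboring clusters.

We use the following numbers:
\begin{itemize}
\item $n_1$ is the number of critical beads;
\item $n_2$ is the number of the other beads in chains that are not direct;
\item $n_3$ is the number of beads in direct chains;
\item $b$ is the largest number of disjoint blocks, each having at least two vertices and each contained in a cluster that is not a critical bead.
\end{itemize}
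Put $n_*=n_2+n_3+b$.

\begin{lemma}\label{levels}
There is an absolute constant $C_0$ with the following property. For every $\mu_0>0$ there is $\mu\in[\mu_0,2\mu_0]$ such that, if the set of short edges is $E_\mu=\{e:\ell_e\le\mu\}$, then
\[
\mu_0h\le C_0\gain,\qquad\ell(E_\mu)\le C_0(\gain+\mu_0n_*).
\]
\end{lemma}

\begin{proof}
All constants in this proof are absolute. Given $D\subset E'\subset E$, let $X$ be a spanning forest of $E'\setminus D$ of minimal weight. Let $Y_0$ be one for the graph obtained from $E'$ by contracting $D$. Take $Y=D\cup Y_0$ and $B=E'\setminus(X\cup Y)$. With $L_s=(E'\setminus D)\setminus E_s$, this triple gives
\begin{equation}\label{layer}
\gain\ge\ell(E'\setminus D)-\ell(X)-\ell(Y_0)
=\int_0^\infty\big(|L_s|-|X\cap L_s|-|Y_0\cap L_s|\big)\,ds .
\end{equation}

{\it Step 1: irregular clusters.}
Let $n(s)$ be the number of clusters at level $s$, that is, when $E_s$ is the set of short edges. Put
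\[
\Delta(s)=|E\setminus E_s|-2(n(s)-1)=2+\tfrac12\sum_{\rm clusters}(\text{degree}-4).
\]
Degrees are even, and they are at least four if $n(s)\ge2$. So $\Delta(s)\ge0$, and the irregular clusters have total degree at most $6\Delta(s)$. A minimal spanning tree has $n(s)-1$ edges outside $E_s$. Taking $E'=E$ and $D=\emptyset$ in (\ref{layer}), we obtain
\begin{equation}\label{Delta}
\int_0^\infty\Delta(s)\,ds\le\gain .
\end{equation}

{\it Step 2: the bound on $h$.}
Fix a level $\mu$ and contract its clusters. Two regular clusters are joined by at most two edges. The double edges between regular clusters form disjoint paths, which we call strings; a string may be a single cluster. Exactly four edges leave a string, and its inner clusters are beads. If there are $n'$ strings, then $h\le6\Delta(\mu)+8n'$.

Call a string good if the four edges leaving it form a forest and end in regular clusters. Let $U$ be a string such that neither $U$ nor any adjacent string touches an irregular cluster. We claim that $U$ or an adjacent string is good. If $U$ is not good, then its two end clusters are distinct and have the same two neighbors $y,y'$. If the string $U'$ containing $y$ is not good either, its other end must be $y'$. Then no edge leaves $U\cup U'$, which is impossible.

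Each string has at most four neighbors. We can therefore choose $j\ge cn'-C\Delta(\mu)$ good strings, no two of which are adjacent or adjacent to a common string. Let $D$ be the set of the $4j$ edges leaving them. It is a forest on the clusters of every level $s\le\mu$, and $\Gamma-D$ has at least $j+1$ components. Apply (\ref{layer}) with $E'=E$ and the weights truncated at $\mu$. For $s<\mu$,
\[
|L_s|=|E\setminus E_s|-4j,\qquad|X\cap L_s|\le n(s)-1-j,\qquad|Y_0\cap L_s|=n(s)-1-4j .
\]
The integrand is at least $\Delta(s)+j$, so $\gain\ge\mu j$ by (\ref{trunc}). Hence $h\le C(\Delta(\mu)+\gain/\mu)$. By (\ref{Delta}) there is $\mu\in[\mu_0,2\mu_0]$ with $\Delta(\mu)\le\gain/\mu_0$. We fix this $\mu$, and the first inequality follows.

{\it Step 3: rungs.}
By taking alternate beads in each chain, choose pairwise nonadjacent rungs that carry at least half of the total weight of the edges inside rungs. Put the heavier edge of each chosen rung in $B$, its other edge in $X$, and all remaining edges of $\Gamma$ in $Y$. The two vertices of a chosen rung are connected in $Y$ through a neighboring cluster. So the edges inside rungs have total weight at most $4\gain$.

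{\it Step 4: the other short edges.}
Let $E'$ be the set of short edges that are not inside rungs. For $s<\mu$, call a vertex $v\ne o$ {\it free} if its four edges lie in $E'\setminus E_s$ and lead to distinct vertices. Let $F_s$ be the number of free vertices. Let $\beta_s$ be the number of ends of edges of $E'\setminus E_s$ at vertices that are not free.

A vertex that contributes to $\beta_s$ is of one of four kinds:
\begin{itemize}
\item it lies in an irregular cluster of level $s$, or is joined to $o$ by an edge outside $E_s$;
\item it lies in a regular cluster of level $s$ with at least two vertices;
\item it meets an edge outside $E_\mu$;
\item it forms a block with a neighbor, to which it is joined by two edges of $E'$.
\end{itemize}
The second and fourth kinds contribute at most $Cb$. The third contributes at most $C(h+n_2+n_3)$. Hence
\begin{equation}\label{beta}
\beta_s\le C(\Delta(s)+h+n_*).
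\end{equation}

Consider the non-root vertices whose four edges lie in $E'$ and lead to distinct non-root vertices. Among them choose a maximal set $\mathcal Z$ with pairwise disjoint closed neighborhoods, and let $D$ be the set of edges meeting $\mathcal Z$. This choice does not depend on $s$. Let $j_s$ be the number of vertices of $\mathcal Z$ that are free and have only free neighbors. By maximality, a path of length at most three, whose inner vertices are free, leads from any free vertex to one of these $j_s$ vertices or to a vertex that is not free. So $F_s\le C(j_s+\beta_s)$.

A forest has no more edges than the number of vertices it touches. Therefore, in (\ref{layer}),
\[
|L_s|\ge2F_s-4j_s-5\beta_s,\qquad|X\cap L_s|\le F_s-j_s+\beta_s,\qquad|Y_0\cap L_s|\le F_s-4j_s+\beta_s .
\]
Thus $\int_0^\mu(j_s-7\beta_s)\,ds\le\gain$, and
\[
\ell(E')\le\int_0^\mu(2F_s+\beta_s)\,ds\le C\gain+C\int_0^\mu\beta_s\,ds .
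\]
Now use (\ref{beta}), (\ref{Delta}) and Step 2.
\end{proof}

In direct chains we get decay from the infrared cutoff. Put
\[
\Pi=\prod_{v\ne o}\jb{u_v,x_v}^2\prod_{e\text{ not at }o}\jb{y_e}^2 .
\]

\begin{lemma}\label{direct}
Suppose that $\ell_e\le2\mu_0$ for all short edges. Let $E_{\rm dir}$ contain one edge from each link of each direct chain. Then
\[
|A|^{1/200}\le C^m\,\Pi\prod_{e\in E_{\rm dir}}e^{2\mu_0}\jb{u_e}^{-1}.
\]
\end{lemma}

\begin{proof}
Complete each such link $\{e,e'\}$ to a cycle by paths inside its two beads. Let
\[
\rho_e=\sum_{a}\big(e^{2\mu_0}+\jb{y_a}\big)+\sum_v\jb{u_v,x_v},
\]
where the sums run over the edges and vertices of this cycle. The time differences around a cycle add up to zero, so $|u_e+u_{e'}|\le\rho_e$.

Vary the flow around the cycle, with $k_e$ as parameter. The vector $k_e-k_{e'}$ stays fixed, and on the support of the integrand it is bounded away from zero. The phase $u_e(\omega_{k_e}-\omega_{k_{e'}})$ is linear in $k_e$, with gradient $u_e(k_e-k_{e'})$. The rest of the integrand has bounded support in $k_e$, and its derivatives of order $j\le400$ are at most $C\rho_e^j$. Integration by parts bounds the integral over $k_e$ by $C(\rho_e/\jb{u_e})^{400}$.

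The cycles of the links in even position along the chains are vertex-disjoint. Choose a spanning tree, avoiding $e_0$, that contains each of these cycles except for its edge $e$. The integrals over the variables $k_e$ then factorize, so all the bounds hold at once. The same is true for the links in odd position. Take the geometric mean of the two results. Each edge or vertex lies on at most two of the cycles, so $\prod\rho_e\le C^m\,\Pi\prod e^{2\mu_0}$.
\end{proof}

\section{Summation over graphs}

The configurations that obstruct the gain are rare enough to compensate.

\begin{lemma}\label{count}
Let $m\le M$. The number of admissible graphs with a set of short edges, having given values of $m,\nu,w,h,n_1,n_2,n_3,b$, is at most
\[
C^mM^{\,w-\nu+1-n_1-n_2-n_*/6+h}.
\]
It is also at most $C^mm^{\,w-\nu+1-b}$, and $b\le w-\nu+1$ if any such graph exists.
\end{lemma}

\begin{proof}
There are at most $C^m$ ways to mark a set of edges or vertices, or to write a number of size $O(m)$ as an ordered sum. We use this freely.

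Cut the $w-\nu+1$ interaction lines outside a spanning tree of the strand graph. The points on each strand are ordered, so what remains is a marked plane tree of size $O(m)$. There are at most $C^m$ of these, and at most $(2m)^{w-\nu+1}$ ways to rejoin the cut lines. Hence there are at most $C^mm^{w-\nu+1}$ graphs. This count uses only connectedness. In particular the number of blocks $U$ with $j$ vertices and a given order is at most
\[
C^jj^{w(U)-1}\le(4C)^jM^{(w(U)-3)_+}.
\]

Suppose that a graph contains a family of disjoint blocks. It is determined, up to $C^m$ choices, by these blocks and by the graph in which each of them is collapsed to one vertex. Collapsing $U$ lowers $w$ by $w(U)-1$. By (\ref{single}), each block with at least two vertices therefore lowers the exponent in our count by at least one. Taking $M=m$ gives the second assertion.

A sequence of consecutive beads is itself a block. Its order is at least the sum of the costs, because the only new closed strands are one between each pair of successive beads whose strands turn back. We count such a block bead by bead. Since $c(U)-(w(U)-3)_+\ge\min(c(U),2)$, it lowers the exponent by at least
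\[
\sum_U\min(c(U),2)-1 .
\]

Apply this first to all chains. Beads of cost $0$ are not consecutive, so the exponent is lowered by at least $n_1+2n_2+n_3/2-h$. Apply it next to the maximal sequences of critical beads, of which there are at most $n_2+h/4$, together with the $b$ blocks. The exponent is then lowered by at least $n_1-n_2+b-h$. The average of these two amounts, with weights $5/6$ and $1/6$, is at least $n_1+n_2+n_*/6-h$.
\end{proof}

\begin{proposition}\label{sum}
Let $d\ge d_0$. For every $K$ there are $\delta\in(0,1)$ and $C_K$ such that the following holds when $T\le M:=\lfloor\delta N\rfloor$. There are functions $\mathcal I_\Gamma$, depending only on the times, with
\[
|A|^{1/100}\le\mathcal I_\Gamma\,\Pi .
\]
Integrate $\mathcal I_\Gamma$ over one time for each non-root vertex, keeping the $u_v$ and the times at the root fixed, and let $I_\Gamma$ be the supremum of the result. Then, for each $\nu\ge2$,
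\[
\sum_{\Gamma:\ m\le M}K^mN^{-w}I_\Gamma\le(C_K/N)^{\nu-1}.
\]
When $\nu=2$, the graphs with $w\ge2$ contribute at most $C_KN^{-3/2}$.
\end{proposition}

\begin{proof}
Take $\mu_0=\log N/(50C_0+50)$ and choose the short edges by Lemma~\ref{levels}. That lemma gives
\[
3h\log N+2\ell(E_\mu)\le C_1\gain+2C_0\mu_0n_*
\]
with an absolute constant $C_1$. We require $d_0\ge1200\,C_1$. Multiply the bounds on $|A|^{1/200}$ from Lemmas~\ref{forests} and \ref{direct}. We see that we can take
\[
\mathcal I_\Gamma=C^m\sum N^{-3h}e^{2C_0\mu_0n_*}
\prod_{e\ne e_0\text{ short}}\jb{u_e}^{-2}\prod_{e\in E_{\rm dir}}e^{2\mu_0}\jb{u_e}^{-1}.
\]
The sum is over all possible sets of short edges. In the self-energy case $e_0$ is short only if all edges are.

For each term choose a spanning tree that avoids $e_0$ and contains a spanning tree of short edges in each cluster, one edge of each link (including $E_{\rm dir}$), and at most $h$ further edges. Use the $u_e$ on this tree as integration variables; the Jacobian is one. A short edge contributes $C$, an edge of $E_{\rm dir}$ contributes $Ce^{2\mu_0}\log N$, and any other edge contributes $2T$. By the choice of $\mu_0$, the integral of the term is at most
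\[
C^mM^{n_1+n_2}N^{-2h}N^{n_*/12}.
\]

Multiply this by $K^mN^{-w}$ and by the first count of Lemma~\ref{count}. Since $\sqrt N\le M\le\delta N$, the result is at most
\[
(CK)^m\,N^{1-\nu}\,\delta^{\,w-\nu+1}\,N^{-h}.
\]
The parameters $h,n_1,n_2,n_3,b$ take at most $C^m$ values, and $m\le3w$ by (\ref{order}). For small $\delta$ the sum over $w\ge\nu-1$ is dominated by a geometric series, which proves the first bound.

Let $\nu=2$ and $w\ge2$. The terms with $h\ge1$ contribute $O(N^{-2})$. If $h=0$ there are no beads. The second count of Lemma~\ref{count}, multiplied by $N^{b/12}$, is then at most
\[
C^m\max(m,N^{1/12})^{w-1}\le(2C)^mN^{1/12}M^{w-2}.
\]
These terms contribute $O(N^{-23/12})$.
\end{proof}

\section{The dressed lines and their kinetic limit}

In this section the contour has one or two loops, and $|\xi_i|\le R$. We keep only the diagrams of $S'$ with $m\le M$, and regard (\ref{W}) and (\ref{Dyson}) as actual equations. The unknown is a continuous causal kernel $g-g_0$, with values in $H^\sigma$ and supported in $\supp\phi$. Its norm is
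\[
\|g-g_0\|=\sup_{\ct,\cs}\|(g-g_0)(\ct,\cs)\|_{H^\sigma}.
\]
Put $a_F=0.39d$ and $a_B=0.59d$. Since $\sigma-a_F>d/2$, every $\varphi\in H^\sigma$ satisfies
\begin{equation}\label{wiener}
\int\jb y^{a_F}|\check\varphi(y)|\,dy\le C\|\varphi\|_{H^\sigma}.
\end{equation}
For interaction lines we use the norm
\[
\|K\|_{\mathcal B}=\sup_{\ct,\cs}\ \jb{t-s}^3\int\jb{t-s,x}^{a_B}|K(\ct,\cs;x)|\,dx .
\]
It is submultiplicative for composition in time and convolution in space, up to a constant independent of $T$.

\begin{lemma}\label{screen}
There is $\varepsilon_0>0$ such that, for $\|g-g_0\|<\varepsilon_0$, equation (\ref{W}) has a solution that is holomorphic in $g$ and the $\xi_i$, with $\|W-W_0\|_{\mathcal B}\le C$. Moreover
\[
\|S_1(\ct,\cs)\|_{H^\sigma}\le CN^{-1}\big(\delta(t-s)+\jb{t-s}^{-3}\big).
\]
\end{lemma}

\begin{proof}
Put $u=t-s$. The bubble has the form
\[
\hat P(q)=-\int e^{-iu(\omega_{k+q}-\omega_k)}\varphi_1(k+q)\varphi_2(k)\,\bar dk
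\]
with compactly supported $\varphi_1,\varphi_2\in H^\sigma$. The phase has gradient $uq$ in $k$. Integrate by parts $\sigma$ times. Then $\hat V\hat P$ is $u^{-\sigma}$ times a sum of terms, each of which is a $C_c^\infty$ function of $q$ times the Fourier transform of a product of two $L^2$ functions. Hence $\|V*P\|_{L^1}\le C\jb u^{-\sigma}$.

Also $\|\jb x^\sigma G\|_{L^2}\le C\jb u^\sigma$, and so $\|\jb x^{2\sigma}V*P\|_{L^1}\le C\jb u^{2\sigma}$. H\"older's inequality now gives $\|\jb{u,x}^{2\sigma/3}V*P\|_{L^1}\le C$. Since $a_B+3\le2\sigma/3$, the kernel $K=W_0\circ P$ is a bounded quadratic function of $\phi^2g$ with values in $\mathcal B$.

By a Neumann series it suffices to invert $1-K$ for $g=g_0$. A causal kernel preserves the space of functions that agree on the two branches of each loop. On this space, and on the quotient by it, the kernel acts loop by loop through
\[
K^R={\bf 1}_{t>s}(K^>-K^<)\qquad\text{and}\qquad K^A={\bf 1}_{t<s}(K^<-K^>),
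\]
respectively. So $1-K$ is block triangular, and we need only invert $1-K^R$ and $1-K^A$.

For $g=g_0$, the operator $1-K^R$ is a convolution in time with symbol $1+z(\epsilon_{f_0}-1)$. This symbol is holomorphic and bounded away from zero in the upper half plane, so the inverse is again retarded and can be restricted to $[0,T]$. Write the inverse as $1+K^R+(K^R)^2(1-K^R)^{-1}$. The symbol of the last term is compactly supported in $q$ and is $O(\jb\lambda^{-2})$, together with all its derivatives. Its kernel therefore decays rapidly in $(u,x)$. The advanced part is treated in the same way, with the conjugate dielectric function.

Finally, (\ref{disp}) and (\ref{wiener}) give $|G|\le C\jb{u,x}^{-a_F}$. Since $\hat W$ has compact support, its weighted $L^1$ norm controls its weighted $L^2$ norm. Thus
\[
N\|S_1\|_{H^\sigma}\le C\|\jb{u,x}^\sigma WG\|_{L^2}\le C\|\jb{u,x}^{a_B}W\|_{L^1},
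\]
because $\sigma\le a_F+a_B$.
\end{proof}

\begin{lemma}\label{higher}
Let $\|g-g_0\|<\varepsilon_0$, let $\delta$ be small and let $T\le M=\lfloor\delta N\rfloor$. Then
\[
\sup_{\ct}\int\big(\|S'(\ct,\cs)\|_{H^\sigma}+\|S'(\cs,\ct)\|_{H^\sigma}\big)\,|d\cs|\le CN^{-3/2}.
\]
\end{lemma}

\begin{proof}
Take the vertex containing $\ct$ as the root. Expand $\phi^2g$ and $\hat W$ in plane waves, keeping factors $\chi$ and $\zeta$. At fixed times a diagram becomes a superposition of functions
\[
\tilde A(k)=e^{\pm i(t-s)\omega_k}\phi_k^2A(k).
\]
We must show that no derivatives are lost.

Give an edge the length $\jb{u_e}+\jb{y_e}$, and an interaction line the length $\jb{u_v,x_v}$. Let $\Xi$ be the length of a shortest path between the two external points. Then $|t-s|\le\Xi$. Routing $k$ along this path and differentiating under the integral sign gives $\|\tilde A\|_{H^{100\sigma}}\le C^m\Xi^{100\sigma}$.

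Let $U_1\ge U_2$ be the two largest $\jb{u_e}$. By interpolation, Lemma~\ref{forests} and Proposition~\ref{sum},
\[
\|\tilde A\|_{H^\sigma}\le C^m\Xi^\sigma\|\tilde A\|_2^{0.98}\|\tilde A\|_\infty^{0.01}
\le C^m\,\Xi^\sigma(U_1U_2)^{-0.49d}\,\mathcal I_\Gamma\,\Pi .
\]
Let $Y_1\ge Y_2\ge Y_3$ be the three largest $\jb{y_e}$, and let $\rho$ be the largest $\jb{u_v,x_v}$. We have
\[
\Xi\le Cm(U_1+Y_1),\qquad\Xi\le Cm(U_1+\rho+Y_3),\qquad U_1\le Cm(U_2+\rho).
\]
The first inequality uses the open strand as a path. The second holds because $\Gamma-e_0$ stays connected when two edges are removed. The third holds because every edge lies on a cycle of $\Gamma-e_0$.

It follows that $\Xi$ is at most $Cm^2$ times one of the numbers
\[
U_2,\qquad\min(U_1,\rho),\qquad Y_3,\qquad\min(Y_1,\rho).
\]
Each of the corresponding exponents $0.98d$, $0.49d+a_B-2$, $3(a_F-2)$ and $a_F+a_B-4$ exceeds $\sigma$. In all four cases, therefore,
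\[
\|\tilde A\|_{H^\sigma}\le C^m\,\mathcal I_\Gamma\prod_e\jb{y_e}^{a_F}\prod_v\jb{u_v,x_v}^{a_B}.
\]

Integrate over the $y_e$ and $x_v$ by means of (\ref{wiener}) and Lemma~\ref{screen}. This leaves $C^m\mathcal I_\Gamma\prod_v(\delta(u_v)+\jb{u_v}^{-3})$. Integrating over the times and summing over the branches gives $C^mI_\Gamma$. Now apply Proposition~\ref{sum}, and recall that the diagrams with $w=1$ carry the factor $N^{-2}$.
\end{proof}

\begin{proposition}\label{kinetic}
There is $\tau_1>0$ such that, for $T=\tau_1N$, the truncated equation (\ref{Dyson}) has a solution with $\|g-g_0\|<\varepsilon_0/2$. It is holomorphic in the $\xi_i$, and its Taylor series agrees with the formal series up to total order $M$.

Equation (\ref{LB}) has a unique solution $f$ on $[0,\tau_1]$ in the class of Theorem~\ref{main}. On one loop and at $\xi=1$, the function $\bar f(t)=-g^<(t,t)$ satisfies
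\[
\sup_{t\le T}\|\bar f(t)-f(t/N)\|_{H^\sigma}\le CN^{-1/2}.
\]
\end{proposition}

\begin{proof}
Since $H^\sigma$ is an algebra, the two lemmas show that $g-g_0\mapsto g_0\circ S\circ g$ is a holomorphic map from the ball of radius $\varepsilon_0$ into the ball of radius $CT/N$. For small $\tau_1$, Cauchy's estimate makes it a contraction on the ball of radius $\varepsilon_0/2$. Each interaction line vanishes at $\xi=0$, so the omitted diagrams do not affect the Taylor coefficients of order at most $M$. By a Neumann series we also have $g=g_0+g\circ S\circ g_0$.

Now take one loop and $\xi=1$. The two forms of Dyson's equation show that $g^>$ and $g^<$ are Lipschitz in both times, in $H^\sigma$, with constant $C/N$. Moreover $g^>(t,t)=1-\bar f(t)$. Differentiate both forms and subtract. The exchange term cancels, and Lemma~\ref{higher} gives
\begin{equation}\label{KBeq}
\begin{split}
\partial_t\bar f(t)=\int_0^t\big[&S_1^<(t,s)g^>(s,t)-S_1^>(t,s)g^<(s,t)\\
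&+g^>(t,s)S_1^<(s,t)-g^<(t,s)S_1^>(s,t)\big]\,ds+O(N^{-3/2}).
\end{split}
\end{equation}
Causal kernels compose by the rule $(K\circ L)^{\gtrless}=K^RL^{\gtrless}+K^{\gtrless}L^A$. Hence (\ref{W}) gives
\begin{equation}\label{Wless}
\hat W^{\gtrless}=-\hat V^2(1-K^R)^{-1}\hat P^{\gtrless}(1-K^A)^{-1}.
\end{equation}

For a time-independent $\varphi$ near $f_0$, define kernels $P_\varphi$, $W_\varphi$ and $S_\varphi$ on the whole time axis by inserting $g^>=1-\varphi$ and $g^<=-\varphi$ into $P$, into (\ref{Wless}) and into $S_1$. They depend only on $u=t-s$. For real $\varphi$, the symbols of $1-K^R$ and $1-K^A$ are $\epsilon_\varphi$ and $\bar\epsilon_\varphi$, and
\[
\int e^{i\lambda u}\hat P^>_\varphi(u,q)\,du
=2\pi\int\phi_p^2\phi_{p+q}^2\,\delta(\lambda+\omega_p-\omega_{p+q})\,\varphi_p(1-\varphi_{p+q})\,\bar dp .
\]
For $P^<_\varphi$ the last factor is $\varphi_{p+q}(1-\varphi_p)$. It follows that
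\[
Q(\varphi)=N\int_{\R}\big[(1-\varphi)S^<_\varphi(u)+\varphi\,S^>_\varphi(u)\big]\,du .
\]
We use this formula for complex $\varphi$ as well. By the estimates of Lemma~\ref{screen}, $Q$ is bounded and holomorphic in $H^\sigma$ near $f_0$, hence Lipschitz there. This gives the solution of (\ref{LB}), after a decrease of $\tau_1$.

Fix $t$, put $\varphi=\bar f(t)$, and set $P$ and $W$ equal to zero when one of their times is negative. Since $\jb t\le CN$, for $t',s'\le t$ we have
\[
\int\jb{t'-s',x}^{a_B}\big|V*(P^{\gtrless}-P^{\gtrless}_\varphi)(t',s';x)\big|\,dx
\le C\,\frac{\jb{t-t'}+\jb{t-s'}}{\jb t\,\jb{t'-s'}^{3}} .
\]
All the times that enter (\ref{KBeq}) through (\ref{Wless}) are at most $t$. By the resolvent identity, $W^{\gtrless}-W^{\gtrless}_\varphi$ is a sum of three products, each containing one such difference. The other factors have bounded norm in $\mathcal B$, apart from identity terms. The numerator above uses at most one of the three powers of decay of each factor.

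Thus we may replace $W$ by $W_\varphi$ in (\ref{KBeq}) and extend the integral to $s=-\infty$, with an error $C/(N\jb t)$. Replacing the remaining $g^>$ and $g^<$ by $1-\varphi$ and $-\varphi$ costs $CN^{-2}$. Therefore
\[
\|N\partial_t\bar f-Q(\bar f)\|_{H^\sigma}\le C\big(\jb t^{-1}+N^{-1/2}\big),
\]
and Gronwall's lemma in the variable $t/N$ finishes the proof.
\end{proof}

\section{Proof of the theorem}

We first turn the bounds on graphs into bounds on the coefficients $\eta^{(n)}$. All fields are taken at one time $t\le\tau_1N$, with arbitrary positions and indices.

\begin{lemma}\label{moments}
If $n_1+\dots+n_I\le M$, then
\begin{equation}\label{mom1}
\big|\varrho\big(\eta^{(n_1)\#}\cdots\eta^{(n_I)\#}\big)\big|\le C_I\,R^{-n_1-\dots-n_I}.
\end{equation}
Let $B=\Theta_{1/2}(\eta^{(n)\#})$ and $Y=B^*B+BB^*$. There is a constant $C_2$ such that, if $p\le N$ and $2pn\le M$,
\begin{equation}\label{mom2}
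\varrho(Y^p)\le\big(C_2R^{-2n}\big)^p .
\end{equation}
\end{lemma}

\begin{proof}
Expand (\ref{corr}) in diagrams subject to (\ref{rule}). Discard the components with $m>M$, and replace the formal lines by those of Proposition~\ref{kinetic}. This produces a holomorphic function on the polydisc $|\xi_i|\le R$ that has the correct Taylor coefficients up to total order $M$. By Cauchy's inequality it suffices to bound this function.

A single propagator is bounded by $C$. Expand any other component in plane waves as in Lemma~\ref{higher}, and use $|A|\le C^m|A|^{1/100}$. For a given assignment of its points to loops and branches, the component is at most $C^mN^{-w}I_\Gamma$. The external positions only shift the $y_e$ at the root, and these do not enter $\Pi$. By (\ref{rule}), the assignment to loops is determined by the labels of the external points and by the set of lines that stay on one loop. So a graph has at most $C^m(2\nu)!$ labellings and assignments, with $C$ independent of $I$. By Proposition~\ref{sum},
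\begin{equation}\label{connected}
\text{the components with $2\nu$ given external points sum to $O_\nu(N^{1-\nu})$.}
\end{equation}
This proves (\ref{mom1}).

For (\ref{mom2}) we use $2p$ loops, grouped into $p$ adjacent pairs. Because of the fermionic sign, an anticommutator is the difference between the values of the same diagrams for the two orders of the loops of its pair. Only the lines that join these two loops depend on their order. So in the formal series every diagram cancels unless each pair is joined by a line. We make this cancellation before truncating.

By (\ref{rule}), each remaining component contains whole pairs. Consider a component with $\nu$ given pairs. Once we mark the lines that stay on one loop, and one joining line for each pair, the grouping of its external points into pairs is determined. So there are only $C^m\nu!$ labellings and assignments, and these components sum to at most $C^\nu\nu!\,N^{1-\nu}$. Sum over the $2^p$ orders and over the partitions of the pairs into $j$ components. The total is at most
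\[
C^p\sum_{j=1}^p\frac{p!}{j!}\binom{p-1}{j-1}N^{j-p}\le(2C)^p,
\]
because $p\le N$.
\end{proof}

The constants $K$ for which Proposition~\ref{sum} has been used depend only on the bounds of Lemma~\ref{screen}. Thus $\delta$, and then $\tau_1$, can be fixed once and for all. Define
\[
\tilde\eta=\sum_{n<M/8}\eta^{(n)},\qquad r=\eta-\tilde\eta .
\]
The operator norm of $\tilde\eta$ may be very large. The next lemma takes the place of a bound on it.

\begin{lemma}\label{right}
Let $X$ and $X_1$ belong to the CAR algebra, with $X^*X\le X_1$. Then
\[
\|X\tilde\eta^\#\Omega\|\le C\|X\Omega\|+CR^{-M/16}\|X_1\Omega\|^{1/2}.
\]
The same holds for any shorter partial sum of the series.
\end{lemma}

\begin{proof}
By (\ref{tomita}), $\eta^{(n)\#}\Omega=JBJ\Omega$ with $B$ as in Lemma~\ref{moments}. Put $Y'=JYJ$. Since $JBJ$ commutes with $X$ and $B^*B\le Y$, for all $y>0$ and $p\ge1$ we have
\[
\|X\eta^{(n)\#}\Omega\|^2\le(X\Omega,Y'X\Omega)\le y\|X\Omega\|^2+y^{1-p}(X\Omega,Y'^pX\Omega).
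\]
Since $Y'\ge0$ commutes with $X$ and $X_1$,
\[
(X\Omega,Y'^pX\Omega)\le(X_1\Omega,Y'^p\Omega)\le\|X_1\Omega\|\,\varrho(Y^{2p})^{1/2}.
\]
Take $y=C_2R^{1-n}$ and $p=\lfloor M/(4n+4)\rfloor$. Then $(n+1)p\ge M/8$, and (\ref{mom2}) gives
\[
\|X\eta^{(n)\#}\Omega\|^2\le C_2R^{1-n}\big(\|X\Omega\|^2+R^{-M/8}\|X_1\Omega\|\big).
\]
Take square roots and sum over $n$.
\end{proof}

We can now prove Theorem~\ref{main}. The nonlinearity $F_\alpha(\eta)(x)$ is a superposition of monomials $\eta^*_\beta(x_1)\eta_\beta(x_2)\eta_\alpha(x_3)$ whose total weight is bounded independently of $N$. Let $Z_j$ be the Taylor coefficients of $Z$, so that $\sum Z_j=1$ and $|Z_j|\le CR^{-j}$. The residual
\[
\mathcal E=i\partial_t\tilde\eta+\tfrac12\Delta\tilde\eta-F(\tilde\eta)
\]
is made of the terms $Z_j\,\eta^{(n_1)*}\eta^{(n_2)}\eta^{(n_3)}$ with all $n_i<M/8$ and $j+n_1+n_2+n_3\ge M/8$. By (\ref{mom1}),
\[
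\|\mathcal E\Omega\|+\|\mathcal E^*\Omega\|\le CR^{-M/16}.
\]

Define $\theta(t)\ge0$ by
\[
\theta(t)^2=\|r_\alpha(t,x)\Omega\|^2+\|r_\alpha(t,x)^*\Omega\|^2 .
\]
It does not depend on $x$ or $\alpha$, and $\theta(0)=0$. The Laplacian does not contribute to its derivative. Indeed, by translation invariance $\varrho(r^*\Delta r)$ is the integral of $-|k|^2$ against a positive spectral measure, hence real, and the same is true with $r$ and $r^*$ exchanged.

In each monomial of $F$ or $F^*$ we keep the true fields on the left:
\[
\eta_1\eta_2\eta_3-\tilde\eta_1\tilde\eta_2\tilde\eta_3
=\eta_1\eta_2r_3+\eta_1r_2\tilde\eta_3+r_1\tilde\eta_2\tilde\eta_3 .
\]
The true fields have norm at most $C$ at all times. We remove the approximate fields on the right by Lemma~\ref{right}, with $X=r^\#$ or $X=r^\#\tilde\eta^\#$. Since $(r^\#)^*r^\#\le C+2(\tilde\eta^\#)^*\tilde\eta^\#$, we can take for $X_1$ a polynomial of degree at most four in the approximate fields. Then $\|X_1\Omega\|\le C$ by (\ref{mom1}). Hence
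\[
\frac{d}{dt}\theta^2\le C\theta\big(\theta+R^{-M/16}\big),\qquad\text{and so}\qquad
\theta(t)\le Ce^{Ct}R^{-\delta N/16}.
\]
Choose $\tau_0\le\tau_1$ with $C\tau_0\le\delta\log R/32$. Then
\begin{equation}\label{close}
\theta(t)\le Ce^{-cN}\qquad\text{for }t\le\tau_0N .
\end{equation}

By the Cauchy-Schwarz inequality, the spectral measures of the jointly stationary fields $\eta(t,x)\Omega$ and $\tilde\eta(t,x)\Omega$ differ by at most $C\theta(t)$ in total variation. The first measure is $\chi^2f_N(t)\,\bar dk$. The second is a double sum over $n_1,n_2<M/8$. By (\ref{mom1}), the terms with $n_1+n_2\ge M/8$ are exponentially small. The other terms form the Taylor polynomial of $-\chi^2g^<(t,t)\,\bar dk$ on one loop, evaluated at $\xi=1$. Since $R>1$, this polynomial is within $Ce^{-cN}$ of $\chi^2\bar f(t)\,\bar dk$. Outside $\supp\phi$ all the distributions equal $f_0$. So $\|f_N(t)-\bar f(t)\|_{L^1}\le Ce^{-cN}$, and Proposition~\ref{kinetic} gives the first claim of the theorem.

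For the second claim, fix $n$ and truncate the series at order $M/(8n)$ instead. By (\ref{mom1}), the bound (\ref{close}) persists with a constant $c$ depending on $n$. Telescope a product of $2n$ fields as above and apply Lemma~\ref{right} repeatedly. Each norm $\|X_1\Omega\|$ involves at most $8n$ approximate fields, so (\ref{mom1}) applies. Thus the true $2n$-point function is exponentially close to the approximate one. By Cauchy's inequality, the latter is exponentially close to the value at $\xi_1=\dots=\xi_{2n}=1$ of the holomorphic function in the proof of Lemma~\ref{moments}. By (\ref{connected}), this value is the determinant of the propagators, up to an error $C_n/N$. The case $n=1$ identifies those propagators with the true two-point functions, up to an exponentially small error. Hence $\mathcal D_n(\varrho_t)\le C_n/N$. \hfill$\square$

\section{Appendix: the dynamics, and examples of stable data}

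Restrict both integrations in the interaction term of (\ref{Ham}) to a box. The interaction is then a bounded element of the CAR algebra, and it defines a group of automorphisms. The fields satisfy (\ref{Heis}) with indicator functions inserted, and their norms are constant in time.

All momenta lie in $\supp\chi$, so the Laplacian acts as convolution with a Schwartz function. The right side of (\ref{Heis}) is therefore Lipschitz on bounded fields for the norm $\sup_{\alpha,x}\jb x^{-1}\|\eta_\alpha(x)\|$. In this norm the effect of the indicator functions tends to zero as the box grows. By Gronwall's lemma the fields converge, locally uniformly in time. Duhamel's formula extends the convergence to fields smeared with any Schwartz function, and hence to the whole algebra. This defines the dynamics. Its Taylor coefficients in the coupling constant converge in the same way, which justifies the use of Wick's theorem in infinite volume.

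For given $\phi$ and $f_0$, every sufficiently small multiple of a given potential satisfies the stability condition. For an example with no smallness, let $\hat V\ge0$ be of any size, and let $f_0$ be a radial, strictly decreasing Schwartz function with values in $(0,1)$. Without the form factor,
\[
\epsilon_{f_0}(q,\lambda)=1+\hat V(q)\int_0^\infty\frac{2s\,\kappa_q(s)}{s^2-(\lambda+i0)^2}\,ds,
\]
where
\[
\kappa_q(s)=\int\big(f_0(p)-f_0(p+q)\big)\,\delta(s+\omega_p-\omega_{p+q})\,\bar dp
\]
is positive for $s>0$. The integral over $s$ is positive if $\operatorname{Re}\lambda=0$ and is not real otherwise. By compactness, the values of $\epsilon_{f_0}$ stay at a positive distance from $(-\infty,0]$.

Now take $\phi(k)=\phi_1(k/\Lambda)$ with $\phi_1=1$ near the origin. Since $\hat V$ is supported away from $q=0$, the dielectric function converges uniformly to the one above as $\Lambda\to\infty$. So $f_0$ is stable for all large $\Lambda$, and so are its small smooth perturbations. These data need not be close to a Fermi-Dirac equilibrium.

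\end{document}
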